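\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Universal Non-Uniqueness for AH Einstein Metrics on 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given any finite list of closed oriented 4-manifolds, we remove a 1-handlebody from each and construct asymptotically hyperbolic Einstein metrics on all the complements with one and the same conformal infinity. The metrics are strictly stable, and the differences of their renormalized volumes can be prescribed. In particular, a single conformal class can bound Einstein manifolds with any finite list of finitely presented fundamental groups, or any finite number of Einstein manifolds which are homeomorphic but not diffeomorphic.
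\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction.}

Let $X$ be the interior of a compact 4-manifold with boundary $M$, and let $\rho$ be a defining function for $M$. A metric $g$ on $X$ is \emph{asymptotically hyperbolic (AH) Einstein} if
\[
\Ric_g=-3g
\]
and $\rho^2g$ extends to a smooth metric on $X\cup M$. The conformal class $[\gamma]$ induced on $M$ is the \emph{conformal infinity}, and $(X,g)$ is a \emph{filling} of $[\gamma]$. We call $g$ \emph{strictly stable} if the Einstein operator $L=D^*D-2\mathring R$ has positive spectrum on $L^2$ symmetric 2-tensors. The renormalized volume of $g$ is denoted by $\V(g)$.

A basic question about the Dirichlet problem for these metrics is how much the conformal infinity says about the filling. In the AdS/CFT correspondence, the fillings of a class $[\gamma]$ are the competing phases of one boundary theory, and $\V$ is proportional to their action \cite{Wi}. So the question is also which phases can compete.

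Hawking and Page \cite{HP} found that $S^1\times S^2$ can be filled by both $S^1\times\R^3$ and $\R^2\times S^2$. There is a similar competition between the Taub--NUT and Taub-bolt fillings of squashed spheres \cite{CEJM}. Anderson \cite[\S4]{A1} examined such examples and showed that a flat 3-torus has infinitely many fillings, obtained by Dehn surgery from the toral black hole. Further examples come from Dehn filling of other cusps \cite{Cr,LL}, from boundary connected sums \cite{MP}, and from bifurcation \cite{De}. In all of these, the fillings of a given class are closely related: they differ by Dehn surgeries or by exchanging one explicit summand for another. The general existence results are perturbative \cite{GL,Bi,Le}, or concern fillings of very simple topology such as the ball \cite{CG,MWYZ}.

Our main result is that, in general, the fillings of a conformal class need not be related at all. Write $H_N=\natural_N(S^1\times B^3)$, so that $\partial H_N=\#_N(S^1\times S^2)$.

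\begin{theorem}\label{main}
Let $Z_1,\dots,Z_k$ be any closed, connected, oriented smooth 4-manifolds, and let $v_1,\dots,v_k$ be real numbers. There are an integer $N$, embeddings $H_N\subset Z_j$, and a smooth metric $\gamma$ on $\partial H_N$ such that:
\begin{enumerate}
\item[(i)] each $X_j=Z_j\setminus H_N$ carries a strictly stable AH Einstein metric $g_j$ with conformal infinity $[\gamma]$;
\item[(ii)] $\V(g_i)-\V(g_j)=v_i-v_j$ for all $i,j$.
\end{enumerate}
Statement (i) also holds for every conformal class sufficiently close to $[\gamma]$.
\end{theorem}

No information is lost in removing $H_N$. The manifold $X_j$ has the same fundamental group as $Z_j$. It also determines $Z_j$ up to diffeomorphism, because every diffeomorphism of $\partial H_N$ extends over $H_N$ \cite{Ce,LP}. Taking all $v_j$ equal, we see that any finite collection of 4-manifolds occurs in this sense as a set of coexisting stable phases.

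If $Z_j$ is simply connected, then $X_j\cong Z_j\#(S^4\setminus H_N)$. Since the $K3$ surface has infinitely many smooth structures \cite{GS}, we obtain the second part of the following corollary.

\begin{corollary}
Any $k$ finitely presented groups are the fundamental groups of AH Einstein fillings of a single conformal 3-manifold. For every $k$, there is a conformal 3-manifold with $k$ simply connected AH Einstein fillings which are homeomorphic and pairwise non-diffeomorphic.
\end{corollary}

In some cases nothing needs to be removed. Let $A\cup B\subset S^3$ be a link such that each of $A$ and $B$ is a nonempty unlink. Let $X_A$ be the handlebody with dotted circles $A$ and 0-framed 2-handles along $B$, and define $X_B$ by exchanging the roles. Both are bounded by the 0-surgery on $A\cup B$.

\begin{theorem}\label{cork}
The interiors of $X_A$ and $X_B$ carry strictly stable AH Einstein metrics with the same conformal infinity, and with any prescribed difference of renormalized volumes.
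\end{theorem}

Applied to Akbulut's cork \cite{Ak}, this gives two contractible fillings of one conformal class for which the identity of the boundary extends to a homeomorphism, but not to a diffeomorphism.

\medskip

We describe the proof of Theorem \ref{main}. All the $Z_j$ arise from one manifold $Z$, by surgering or blowing down a family $\A_j$ of disjoint 2-spheres. Topologically, these operations are the Hawking--Page and the bolt--NUT transitions. The difficulty is that spheres from different families intersect, so the transitions cannot be arranged in separate parts of the manifold.

We therefore work with the plumbing of all the spheres. Its boundary is a union of circle bundles over punctured spheres. On each of these we construct a metric with cylindrical ends which admits both kinds of filling. The two requirements are compatible for the following reason. The filling by $S^1\times B^3$ is static, so it exists for every length of the fibers, while the black hole filling exists over an arbitrary base once the fibers are short. A further piece, with several fillings, is placed at each intersection point. The rest of $X_j$ is then added by attaching handles, in a way which does not depend on the filling.

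Several ingredients have precedents. Black hole metrics were used as gluing models in \cite{A3,Ba,Cr,FP}, and slowly varying black holes are familiar from the fluid/gravity correspondence \cite{BHMR}. The attachment of 1-handles is the boundary connected sum of Mazzeo--Pacard \cite{MP}. Gluing Taub--NUT space into a collapsed circle bundle is known in hyperk\"ahler geometry, cf.~\cite{Fo}. The use of one half of the Weyl tensor to prove stability follows \cite{BR,FKS}. Plumbings of two families of spheres are standard in the study of $h$-cobordisms \cite[Ch.~9]{GS}.

The perturbation argument is set up in \S1, and the black hole models in \S2. Handles are attached in \S3. The competing fillings of circle bundles are built in \S4, and the theorems are proved in \S5.

\section{Collared Metrics and Perturbation.}

Throughout, $\Delta=\tr D^2$, and
\[
s=\tfrac74,\qquad s'=\tfrac{15}8 .
\]
A tensor is $O(\rho^a)$ if it and each of its covariant derivatives has $g$-norm at most a constant times $\rho^a$. Bounded geometry means a positive lower bound on the injectivity radius, together with bounds on the curvature and all its derivatives.

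Let $\bar X=X\cup M$ be a 4-manifold with boundary $M$, not necessarily compact. A complete metric $g$ on $X$ is \emph{collared}, with complete \emph{boundary metric} $\gamma$, if there is a collar $M\times[0,c)$ whose second coordinate extends to a positive function $\rho$ on $X$, such that:
\begin{enumerate}
\item[(a)] $g$ and $\gamma$ have bounded geometry;
\item[(b)] $g=\rho^{-2}(d\rho^2+\gamma)+O(\rho^{s'})$ on the collar;
\item[(c)] $d\log\rho=O(1)$, and $\log\rho$ is bounded off the collar.
\end{enumerate}
Then $\Ric_g+3g$ and the Weyl tensor $W$ are $O(\rho^{s'})$.

A sequence of collared metrics is \emph{uniform} if all the constants are independent of the index. Its \emph{limits} are the smooth pointed subsequential limits of $(X_i,g_i,\rho_i/\rho_i(p_i),p_i)$, for arbitrary $p_i\in X_i$. If $\rho_i(p_i)\to0$, the limit is the upper half-space $H^4$, with $\rho$ the height function.

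We call $(X,g,\rho)$ \emph{stable} if, for every $\tau\ge0$,
\[
(L+\tau)h=0,\quad |h|\le C\rho^s\qquad\Longrightarrow\qquad h=0 .
\]
A quotient of a stable space is stable.

Let $\lambda$ be the largest eigenvalue of $\mathring R$ on symmetric 2-tensors, and set $P=-\Delta-2\lambda$. Kato's inequality gives $(P+\tau)|h|\le|(L+\tau)h|$ where $h\ne0$. For a collared metric, $\lambda\to1$ as $\rho\to0$, and
\begin{equation}\label{ind}
P\rho^a=\big(a(3-a)-2+o(1)\big)\rho^a .
\end{equation}
The constant $a(3-a)-2$ is positive for $a=s$ and $a=s'$.

\begin{lemma}\label{max}
Let $X$ be complete with bounded curvature, and let $U\subset X$ be open. Suppose $\phi>0$, $|d\log\phi|\le C$ and $P\phi\ge c\phi$ on $U$, with $c>0$. Let $w$ be continuous on $\bar U$, with $w\le C\phi$ on $U$ and $w\le0$ on $\partial U$. If $w$ is $C^2$ and $Pw\le0$ wherever $w>0$, then $w\le0$. The same holds for $P+\tau$.
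\end{lemma}

\begin{proof}
The function $u=w/\phi$ is bounded above. Where it is positive, $\Delta u+2\langle d\log\phi,du\rangle\ge cu$. By the Omori--Yau maximum principle, $\sup u\le0$.
\end{proof}

In particular, $(X,g,\rho)$ is stable if such a $\phi$, comparable to $\rho^s$, exists on all of $X$. This applies to the upper half-space.

Fix a H\"older exponent $\alpha\in(0,1)$. Let $\C^m$ be the space of symmetric 2-tensors $h$ for which
\[
\rho(p)^{-s}\|h\|_{C^{m,\alpha}(B_p(1))}
\]
tends to zero as $p$ leaves all compact subsets of $X$. Its norm is the supremum of this quantity.

\begin{proposition}\label{pert}
Let $(X_i,g_i)$ be a uniform sequence, each $g_i$ being Einstein outside a compact subset of $\bar X_i$. Suppose all its limits are Einstein and stable. Then for large $i$ there are stable Einstein metrics $\hat g_i=g_i+h_i$ with $h_i\in\C^2$ and $\|h_i\|\to0$. They form a uniform sequence with the same collars, boundary metrics and limits as $g_i$. Every isometry of $g_i$ preserving $\rho_i$ preserves $\hat g_i$.
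\end{proposition}

\begin{proof}
For any fixed $T$ and all large $i$, we claim that
\begin{equation}\label{est}
\|h\|_{\C^2}\le C\|(L+\tau)h\|_{\C^0},\qquad 0\le\tau\le T,
\end{equation}
with $C$ independent of $i$. Otherwise there are $h_i$ of norm 1 with $(L+\tau_i)h_i\to0$. By the Schauder estimates, $|h_i(p_i)|\ge c\rho_i(p_i)^s$ at some points $p_i$. A subsequence of $\rho_i(p_i)^{-s}h_i$ converges to a nonzero solution on a limit, which contradicts stability.

Let $d$ be a smoothing of the distance from a point, with uniformly bounded gradient and Hessian. Choose $T$ so large that $(P+T)\phi\ge\phi$ for $\phi=\rho^s$ and for $\phi=\rho^se^{-d}$. If $f$ has compact support, we solve $(L+T)h=f$ by Dirichlet problems on an exhaustion, using $\rho^se^{-d}$ as a barrier. The solution lies in $\C^2$. Thus $L+T:\C^2\to\C^0$ has dense range. By \eqref{est} and the continuity method, $L$ is invertible, with uniformly bounded inverse.

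Now consider the Einstein equation in Bianchi gauge \cite{Bi},
\begin{equation}\label{gauge}
\Ric_{g+h}+3(g+h)+\delta^*_{g+h}\omega=0,\qquad \omega=\delta_gh+\tfrac12d\tr_gh .
\end{equation}
Put $E=\Ric_g+3g$. The left side of \eqref{gauge} is $E+\frac12Lh+E*h+Q(h)$. Here $*$ is a contraction, and for small $h,h'$,
\[
\|Q(h)-Q(h')\|\le C(\|h\|+\|h'\|)\|h-h'\| .
\]
The tensors $E_i$ belong to $\C^0$ and are uniformly $O(\rho^{s'})$. They tend to zero uniformly, with all derivatives, because all limits are Einstein. As $s'>s$, it follows that $\|E_i\|_{\C^0}\to0$. The contraction principle gives a unique small solution $h_i$. By uniqueness it has the symmetries of $(g_i,\rho_i)$.

For the metric $g+h$, the Bianchi identity gives $D^*D\omega=\Ric(\omega)$. Together with \eqref{gauge}, this yields
\[
\tfrac12\Delta|\omega|^2=|D\omega|^2+3|\omega|^2+\tfrac12\langle\omega,d|\omega|^2\rangle .
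\]
Since $\omega\to0$ at infinity, $\omega=0$. Hence $g+h$ is Einstein.

Equation \eqref{gauge} also gives $|Lh_i|\le C\rho^{s'}$. Apply Lemma \ref{max} on a thin collar, with $\phi=\rho^s$ and $w=|h_i|-C'\rho^{s'}$. By \eqref{ind}, we get $|h_i|\le C'\rho^{s'}$, and elliptic estimates give the same bound for the derivatives. So $\hat g_i$ is uniform, with the same limits as $g_i$.

Finally, any tensor violating the stability of $\hat g_i$ has $\tau\le T$, by Lemma \ref{max}. The limit argument used for \eqref{est} excludes such tensors for large $i$.
\end{proof}

\begin{remark}\label{smooth}
If $\bar X_i$ is compact, we can arrange that $\hat g_i$ is smoothly conformally compact and strictly stable. We use two known results.

First, for a smoothly conformally compact metric with curvature tending to $-1$, and $\tau\ge0$, the operator $L+\tau$ is Fredholm on $L^2$. It is also Fredholm of index zero between the H\"older spaces of weight $\rho^a$, for $0<a<3$, and its kernel there is its $L^2$ kernel \cite[Thm.~C, Prop.~D]{Le}. Second, a $C^2$ conformally compact Einstein 4-manifold with smooth conformal infinity is smoothly conformally compact, after a change of collar fixing the boundary \cite[Thm.~A]{CDLS}.

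Before applying the proposition, use a cutoff in $\log\rho$ to make $g_i$ equal to
\[
\rho^{-2}\big(d\rho^2+\gamma_i-\rho^2(\Ric_{\gamma_i}-\tfrac14\operatorname{scal}_{\gamma_i}\gamma_i)\big)
\]
on a collar whose width tends to zero. The hypotheses still hold. Now $E_i=O(\rho^3)$, so $Lh_i$ has weight $\rho^3$. By the first result, $h_i$ has weight $\rho^{5/2}$. Hence $\hat g_i$ is $C^2$ conformally compact, and the second result applies. The first result and stability then show that $L$ has no spectrum in $(-\infty,0]$.
\end{remark}

Two elementary operations will be used repeatedly.

\smallskip
\noindent\emph{Change of collar.} Let $u$ be a function on $M$, bounded with all its derivatives. A metric collared with respect to $\gamma$ is also collared with respect to $e^{2u}\gamma$. To see this, take the geodesic collar of $g'=\rho^{-2}(d\rho^2+\gamma)$ associated with $e^{2u}\gamma$, as in \cite[Lemma 5.2]{GL}. Since $\Ric_{g'}+3g'=O(\rho^2)$, the boundary is totally geodesic in the new compactification, which gives (b). The new collar depends smoothly and locally on $\gamma$ and $u$.

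\smallskip
\noindent\emph{Patching.} Suppose regions in two uniform sequences $g_i'$, $g_i''$ are identified, respecting the collars, along a slab $\{0\le u\le1\}$. Here $u$ has uniformly bounded derivatives on $X$ and on $M$, and is independent of $\rho$ in the collar. Suppose that, under this identification, both sequences converge near the slab to the same model. For a cutoff function $\chi$, the metrics $\chi(u)g_i'+(1-\chi(u))g_i''$ join the two sides into a uniform sequence, which converges to that model near the slab. Its boundary metric is the same combination of $\gamma_i'$ and $\gamma_i''$. In particular, it depends only on the boundary data.

\section{Black Hole Metrics.}

Let $\sigma_\kappa$ be a surface metric of constant curvature $\kappa\in[-1,\frac13)$. Set
\[
r_+=\tfrac13\big(1+\sqrt{1-3\kappa}\big),\qquad m=r_+^2(1-r_+)\ge0,\qquad V=r^2+\kappa-\frac{2m}r .
\]
Then $V(r_+)=0$ and $V'(r_+)=2$. Hence the black hole metric
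\begin{equation}\label{bh}
V^{-1}dr^2+Vd\theta^2+r^2\sigma_\kappa=dt^2+a_\kappa(t)^2d\theta^2+r_\kappa(t)^2\sigma_\kappa,\qquad\theta\in\R/2\pi\Z,
\end{equation}
is smooth at the horizon $\{t=0\}=\{r=r_+\}$. It is Einstein, cf.~\cite[\S4]{A1}. For $\kappa=-1$ it is hyperbolic, with $a_\kappa=\sinh t$ and $r_\kappa=\cosh t$. For $\kappa=0$ we call it the \emph{flat black hole}.

\begin{lemma}\label{stab}
For $-1\le\kappa\le0$ and $\sigma_\kappa$ complete, the metric \eqref{bh} is stable with $\rho=1/r$. The space $H^4$ is stable with $\rho=1/\cosh t$, where $t$ is the distance from a point or from a geodesic.
\end{lemma}

\begin{proof}
In the last two cases, a direct computation gives $P\rho^s\ge(s(3-s)-2)\rho^s$.

The curvature operator of \eqref{bh} is diagonal. The sectional curvature is $-1+2m/r^3$ on the $(r,\theta)$-plane and on its orthogonal complement, and $-1-m/r^3$ on the mixed planes. So $\lambda=1+4m/r^3$. Since $\Delta=r^{-2}\partial_r(r^2V\partial_r)$ on functions of $r$,
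\begin{equation}\label{Pr}
Pr^{-a}=\Big(a(3-a)-2-\frac{\kappa a(a-1)}{r^2}+\frac{2m(a^2-4)}{r^3}\Big)r^{-a}.
\end{equation}
In particular, $Pr^{-2}=-2\kappa r^{-4}$. If $\kappa<0$, then $\phi=r^{-2}+\delta r^{-s}$ satisfies $P\phi\ge c\phi$ for small $\delta>0$, and Lemma \ref{max} applies.

Let $\kappa=0$. We may take the surface to be $\R^2$. The trace of a solution $h$ is bounded and is killed by $-\Delta+6+\tau$, so it vanishes. Put $\phi=r^{-2}$, so that $P\phi=0$. For compactly supported $\chi$,
\[
\int|d\chi|^2|h|^2=\int\langle(L+\tau)\chi h,\chi h\rangle\ge\int|D(\chi h)|^2-2\lambda\chi^2|h|^2=\int\phi^2|D(\chi h/\phi)|^2 .
\]
Since $s>\frac32$, the integral of $|h|^2$ per unit area of $\R^2$ is bounded. Let the cutoff in $r$ tend to infinity, and then use logarithmic cutoffs on $\R^2$. The left side tends to zero, so $h/\phi$ is parallel. A nonzero parallel trace-free tensor would split the metric locally. This is impossible, because the curvature is negative for large $r$.
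\end{proof}

Next we let the parameters vary slowly. Let $M_i\to\Sigma_i$ be circle bundles over surfaces, with connection forms $\eta_i$ of period $2\pi$ and metrics $\gamma_i=\eta_i^2+\sigma_i$. Let $K_i$ be the curvature of $\sigma_i$. We call the sequence \emph{slowly varying} if:
\begin{itemize}
\item the injectivity radius of $\sigma_i$ is bounded below, and $-1\le K_i\le o(1)$;
\item $dK_i$ and $d\eta_i$ tend to zero uniformly, with all derivatives.
\end{itemize}

\begin{lemma}\label{slow}
The disc bundles bounded by a slowly varying sequence carry a uniform sequence of metrics, with boundary metrics $\gamma_i$, whose limits are Einstein and stable. These metrics equal \eqref{bh} over any open set on which $K_i$ is constant and $d\eta_i=0$.
\end{lemma}

\begin{proof}
Since $dr/dt=r(1+O(r^{-2}))$, there is a constant $c(\kappa)>0$, smooth in $\kappa$, such that $a_\kappa$ and $r_\kappa$ are both $\rho^{-1}(1+O(\rho^2))$ for $\rho=c(\kappa)e^{-t}$. Let $\chi(t)$ vanish near $0$ and equal 1 for $t\ge1$. Omitting the index, define
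\[
g=\big(dt-\chi(t)\,d\log c(K)\big)^2+a_K(t)^2\eta^2+r_K(t)^2\sigma .
\]
This is smooth at $t=0$. For $t\ge1$ its first term is $d\rho^2/\rho^2$, where $\rho=c(K)e^{-t}$. Thus the sequence is uniform. In any limit other than the upper half-space, $K$ is a constant in $[-1,0]$ and the connection is flat. Such a limit is a quotient of \eqref{bh}, so Lemma \ref{stab} applies.
\end{proof}

The construction is local over $\Sigma_i$, so it can be used on one side of a patching.

A \emph{slope} on a torus $T^2$ is a primitive homology class, up to sign. Let $G(u)$, $0\le u\le1$, be a path of translation invariant metrics on $T^2$, constant near its ends. We call
\begin{equation}\label{neck}
\big([0,\ell]\times T^2,\ dv^2+G(v/\ell)\big)
\end{equation}
a \emph{neck}. Given any slope $\mu$, rescale \eqref{neck} conformally so that the linear circles of slope $\mu$ have length $2\pi$. As $\ell\to\infty$, the result is slowly varying. Lemma \ref{slow} and a change of collar therefore give an approximate filling of the neck by $[0,\ell]\times D^2\times S^1$, in which $\mu$ bounds the disc. It is a flat black hole near both ends. We call it the filling \emph{with slope $\mu$}.

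\section{Handle Attachment.}

We say that compact manifolds $\bar X_1,\dots,\bar X_k$ with the same boundary $M$ are \emph{simultaneously Einstein} if they carry stable collared Einstein metrics with a common boundary metric. They need not be connected.

\begin{proposition}\label{handle}
Simultaneously Einstein manifolds remain so when the same handle of index $0$, $1$ or $2$ is attached to each of them.
\end{proposition}

\begin{proof}
For index 0, add a copy of $H^4$. Otherwise, let $K\subset M$ be the attaching sphere, which is a pair of points or a framed knot. Let $(X,g)$ be any one of the given manifolds.

\smallskip
{\bf Step 1.} We first move $K$ to infinity. Let $x$ be a smooth positive function on $M\setminus K$, equal near $K$ to the $\gamma$-distance from $K$. In the collar put
\[
z=e^{-v}=(x^2+\rho^2)^{1/2},\qquad \sinh t=x/\rho .
\]
If $K$ is a knot, take Fermi coordinates $(x,\theta,y)$ adapted to the framing, with $y$ the arclength. Near $K$, condition (b) gives
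\begin{equation}\label{knot}
g=dt^2+\sinh^2t\,d\theta^2+\cosh^2t\,(dv^2+e^{2v}dy^2)+O(z).
\end{equation}
Near a point, it gives
\begin{equation}\label{point}
g=dt^2+\sinh^2t\,g_{S^2}+\cosh^2t\,dv^2+O(z).
\end{equation}

On $X\cup(M\setminus K)$, the metric $g$ is collared with boundary metric $x^{-2}\gamma$, and with a function $\rho'$ comparable to $\rho/z$. Indeed, near a point where $x=x_0$ is small, divide lengths on $M$ and the function $\rho$ by $x_0$. This only improves (b), and the remaining conformal factor $x_0/x$ has uniformly bounded derivatives. So the change of collar applies uniformly. As $v\to\infty$, the new collar converges smoothly to that of the model in \eqref{knot} or \eqref{point}. We match the two collars by diffeomorphisms which tend to the identity and fix the boundary.

We claim that $(X,g,\rho')$ is still stable. Let $\phi=(\rho/z)^s=(\cosh t)^{-s}$. By \eqref{knot}, \eqref{point} and the computations in Lemma \ref{stab}, we have $P\phi\ge c\phi$ for $z\le z_0$. As in \eqref{ind}, the same holds for $z\ge z_0$ if $\rho$ is small. So it holds on a collar $\{\rho<\rho_0\}$. Suppose $(L+\tau)h=0$ and $|h|\le C(\rho')^s$. Lemma \ref{max}, applied on this collar to $w=|h|-C'\rho^s$, gives $|h|\le C'\rho^s$. Hence $h=0$.

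\smallskip
{\bf Step 2.} For a 1-handle, cut the two regions \eqref{point} near $v=i$ and patch them together, reversing $v$.

For a 2-handle, let $\Sigma_i$ be the following rotationally symmetric surface. It begins with the metric $dv^2+f_i(v)^2dy^2$, where $f_i=e^v$ for $v\le2i$. On $[2i,3i]$, the quotient $p=f_i'/f_i$ decreases from 1 to 0 as a fixed function of $v/i$. The curvature $-p^2-p'$ lies in $[-1,C/i]$, and its derivatives tend to zero. For $v\ge3i$ the surface is a flat cylinder, whose circumference tends to infinity with $i$. Close it off by a fixed smooth cap, scaled to this circumference.

The metrics $d\theta^2+\sigma_i$ on $S^1\times\Sigma_i$ are slowly varying. The metric of Lemma \ref{slow} on $D^2\times\Sigma_i$ equals the model \eqref{knot} for $v\le2i$. Remove $\{v>i+1\}$ from $X$, and patch in the part of $D^2\times\Sigma_i$ beyond $v=i$. Topologically, this attaches $D^2\times D^2$ along $K$ with the given framing.

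In both cases we obtain a uniform sequence. Its limits are $(X,g,\rho')$, the upper half-space, and the spaces of Lemma \ref{stab}. So Proposition \ref{pert} applies. The new boundary metric depends only on $\gamma$, the handle and $i$. It remains to take $i$ large enough for all $k$ manifolds.
\end{proof}

\section{Competing Fillings of Circle Bundles.}

Take the circle bundle of Euler number $e$ over $S^2$, and remove the solid tori over $d$ disjoint closed discs. We call the result the \emph{piece} $M_{e,d}$. It has $d$ ends $T^2\times\R^+$, called \emph{legs}. On the $i$-th leg there are two distinguished slopes: the fiber $f$, and the meridian $\mu_i$ of the removed solid torus. Orientations play no role, so we identify $M_{-e,d}$ with $M_{e,d}$. Note that $M_{1,2}\cong T^2\times\R$ is the complement of the Hopf link, and that $\mu_1,\mu_2$ form a basis of its first homology.

Give a piece a metric which is a flat product on each leg. A \emph{block} is a stable collared Einstein manifold with this boundary metric, such that $\bar X$ consists of a compact part and $d$ ends $D^2\times S^1\times\R^+$. Along each end, the metric is required to converge to the flat black hole filling of the leg with some slope. We describe the topology of a block after truncating its ends. It then has $d$ \emph{faces} $D^2\times S^1$.

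\begin{proposition}\label{blocks}
Suppose $e=0$ and $d\ge1$, or $e=1$ and $d\ge2$. There is a metric on $M_{e,d}$ which is the boundary metric of all the following blocks:
\begin{enumerate}
\item[(B)] the disc bundle, with slope $f$ on every leg;
\item[(T)] a block with slope $\mu_i$ on the $i$-th leg, diffeomorphic to $S^1\times B^3$ if $e=0$ and to $B^4$ if $e=1$;
\item[(P$_i$)] when $(e,d)=(1,2)$, for each of $i=1,2$, the product $D^2\times S^1\times[0,1]$, with slope $\mu_i$ on both legs.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section.

\medskip
{\bf Step 1.} \emph{A static metric with legs.} Start with the hyperbolic manifold
\[
(B^3\times S^1,\ g_{H^3}+\cosh^2t\,d\psi^2),\qquad\psi\in\R/2\pi\Z,
\]
where $t$ is the distance from the center $o\in B^3$. It is stable by Lemma \ref{stab}. Let $p_1,\dots,p_d$ be equally spaced points on the equator of $S^2$. Let $\Gamma\subset SO(3)$ be the dihedral group of order $2d$ preserving them.

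Carry out the 2-handle construction of \S3 along all the circles $\{p_i\}\times S^1$, with the product framing. However, leave out the final caps, so that the flat cylinders continue to infinity. This can be done invariantly under $\Gamma\times O(2)$. Proposition \ref{pert} gives a stable invariant Einstein metric, which must have the form
\[
g_0=g_Y+F^2d\psi^2\quad\text{on }Y\times S^1 .
\]
Here $Y$ is a 3-ball with $d$ half-infinite solid cylinders attached, which we also call legs. Since the correction lies in $\C^2$, the metric $g_0$ is a block with slopes $\mu_i$. We fix the parameter of the construction so large that $F(o)\le2$, and $|W|\le\frac1{10}$ near $\{o\}\times S^1$. After a change of collar, the boundary metric is $\sigma+d\psi^2$ on $\Sigma\times S^1$. The surface $(\Sigma,\sigma)$ is a sphere with $d$ flat cylindrical ends.

\medskip
{\bf Step 2.} \emph{The boundary metric.} If $e=0$, let $\eta=d\psi$. If $e=1$, take $\Gamma$-equivariant coordinates $x\in\R^3$ near $o$, with $g_Y=dx^2+O(|x|)$. Choose a $\Gamma$-equivariant map $\bar Y\setminus\{o\}\to S^2$ which equals $x/|x|$ near $o$, is independent of $\rho$ on a collar, and is constant on each leg. Such a map comes from radial projection, by collapsing small discs about the $p_i$. Use it to pull back the Hopf bundle with its standard connection $\eta$.

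In both cases, for $\eps=1/n$ with $n$ a large integer, set
\[
g_\eps=g_Y+\eps^2F^2\eta^2,\qquad\gamma_\eps=\sigma+\eps^2\eta^2 .
\]
Then $\gamma_\eps$ is a metric on $M_{e,d}$. We will show that it has the required properties for all small $\eps$.

The metrics $\eps^{-2}\gamma_\eps=\eta^2+\eps^{-2}\sigma$ are slowly varying. So Lemma \ref{slow} and Proposition \ref{pert} give (B). If $e=0$, then $g_\eps$ is the quotient of $g_0$ by $\Z_n\subset S^1$, which gives (T).

For (P$_i$), trivialize the bundle over the annulus $\Sigma$ so that the constant sections have slope $\mu_i$. We can arrange that $\eta=d\psi+A$, where $A$ has constant coefficients on the legs. Then $\gamma_\eps$ is the $\Z_n$ quotient of $\gamma_\eps'=\sigma+(d\psi+\eps A)^2$, and $\gamma_\eps'$ converges to $\gamma_0'=\sigma+d\psi^2$. For a cutoff $\chi$ on the collar, consider
\[
g_0+\chi(\rho)\rho^{-2}(\gamma_\eps'-\gamma_0').
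\]
At distance $n$ along each leg, patch this to the flat black hole filling of $\gamma_\eps'$ with the slope of the constant sections. We get a uniform $S^1$-invariant sequence on $Y\times S^1$. Its limits are $g_0$, flat black holes and the upper half-space. Proposition \ref{pert} and division by $\Z_n$ give (P$_i$).

\medskip
{\bf Step 3.} \emph{Inserting Taub--NUT space.} It remains to construct (T) for $e=1$. On $\R^4$, viewed as the Hopf bundle over $\R^3\setminus\{0\}$ with one point added, consider the Taub--NUT metric
\[
g_{TN}=U\,dx^2+U^{-1}\eps^2F(o)^2\eta^2,\qquad U=1+\frac{\eps F(o)}{2|x|}.
\]
We orient it so that its parallel 2-forms $\omega_1,\omega_2,\omega_3$ are self-dual. Then $W^+=0$.

Let $q=|x|+\eps$ near $o$, and extend $q$ to be comparable to 1 elsewhere. On balls of radius $cq$, with the circle unwrapped where necessary, the geometry is bounded at scale $q$. The estimates in this step include derivatives, measured at that scale.

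For $|x|\ge\eps^{1/2}$, the metrics $g_\eps$ and $g_{TN}$ differ by $O(q+\eps/q)$. Interpolate between them on $\eps^{1/2}\le|x|\le2\eps^{1/2}$, using $g_{TN}$ inside. This gives a smooth metric $\tilde g_\eps$. After truncating the legs, the underlying manifold is the cone on the Hopf bundle, that is, $B^4$. The metric is invariant under the group $\hat\Gamma\subset U(2)$ generated by the circle action and the lifts of $\Gamma$.

Let $E=\Ric+3\tilde g_\eps$. It is bounded in the inner region, and is $O(\eps^{-1/2})$ on the interpolation annulus. Outside, it is $O(\eps q^{-3}\rho^{s'})$, because in local trivializations $g_\eps$ is a collared perturbation of $g_0$ of size $\eps/q$. It vanishes on the legs. Multiply the weight in the norm of $\C^2$ by $q^{1/2}$, and that in the norm of $\C^0$ by $q^{5/2}$. Then
\begin{equation}\label{small}
\|E\|\le C\eps^{3/4},\qquad\|Q(h)-Q(h')\|\le C\eps^{-1/2}(\|h\|+\|h'\|)\|h-h'\|,
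\end{equation}
the latter for $\|h\|,\|h'\|\le c\eps^{1/2}$. The operator $h\mapsto E*h$ has norm $O(\eps^{1/2})$.

\begin{lemma}\label{inv}
On $\hat\Gamma$-invariant tensors, $L$ is invertible in these norms, with inverse bounded independently of small $\eps$.
\end{lemma}

\begin{proof}
Suppose the estimate $\|h\|\le C\|Lh\|$ fails as $\eps\to0$. As in Proposition \ref{pert}, we rescale at points $p_\eps$ where the weighted size of $h$ is bounded below. We obtain a nonzero circle-invariant solution of $Lh=0$ on a limit space. There are three cases.

If $q(p_\eps)\ge c$, the limit is a flat black hole, the upper half-space, or $(Y\setminus\{o\})\times S^1$. In the last case $h=O(|x|^{-1/2})$ near a circle of codimension 3, so the singularity is removable. Each possibility contradicts stability.

If $\eps\ll q(p_\eps)\to0$, the components of $h$ are harmonic functions on $\R^3\setminus\{0\}$, bounded by $C|x|^{-1/2}$. So they vanish.

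If $q(p_\eps)\le C\eps$, the limit is Taub--NUT space, and $h=O(|x|^{-1/2})$ at infinity. The trace of $h$ is harmonic, hence zero. Write $h=\sum\alpha_i\otimes\omega_i$, with $\alpha_i$ anti-self-dual and circle-invariant. The equation says that the Hodge Laplacian of each $\alpha_i$ vanishes. By Bochner's formula and the maximum principle, the decaying 1-form $d^*\alpha_i$ is zero. Thus $\alpha_i$ is closed.

The contraction of $\alpha_i$ with the generator of the circle action is therefore $du_i$, for an invariant function $u_i$, and it determines $\alpha_i$. The equation $d\alpha_i=0$ becomes $\Delta_{\R^3}(Uu_i)=0$. Now $Uu_i$ is $O(|x|^{-1})$ at the origin and $O(|x|^{1/2})$ at infinity. Hence $u_i$ is a combination of $1$ and $1/U$. It follows that $h=\alpha_0\otimes\sum c_i\omega_i$, where $\alpha_0$ is a $U(2)$-invariant form. The vector $(c_i)\in\R^3$ is fixed by $\Gamma$. Since $d\ge2$, it is zero. This proves the estimate.

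For fixed $\eps$, the limits at infinity of $\tilde g_\eps$ are stable. The same limit argument then bounds $\|h\|$ by $\|(L+\tau)h\|$ and the supremum of $|h|$ on a compact set. So $L+\tau$ is semi-Fredholm for all $\tau\ge0$. It is invertible for large $\tau$, as in Proposition \ref{pert}. Hence $L$ has index zero, and is invertible.
\end{proof}

By \eqref{small} and Lemma \ref{inv}, equation \eqref{gauge} has a solution of norm $O(\eps^{3/4})$. As in Proposition \ref{pert}, it gives a collared Einstein metric $\hat g_\eps$. This has boundary metric $\gamma_\eps$ and slopes $\mu_i$. We must still prove that it is stable on all tensors, and not only on invariant ones.

\medskip
{\bf Step 4.} \emph{A bound for $W^+$.} We claim that $\hat g_\eps$ satisfies
\begin{equation}\label{Wplus}
|W^+|\le\tfrac12\quad\text{on }\{q\le q_1\},
\end{equation}
for a fixed small $q_1$ and all small $\eps$.

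The estimates of Step 3 give $|W^+|\le C+C\eps^{3/4}q^{-5/2}$ near $o$. The Weitzenb\"ock formula for $W^+$ on an Einstein 4-manifold \cite[16.73]{Be} gives $\Delta|W^+|\ge-(6+C|W^+|)|W^+|$ weakly. Therefore
\[
\Delta|W^+|\ge-\big(C_0+C_1\eps^{3/4}q^{-5/2}\big)|W^+| .
\]
For $g_{TN}$ we have $\Delta=U^{-1}\Delta_{\R^3}$ on invariant functions, and $U\le q/|x|$. So $-\Delta q^{-1/2}\ge\frac14q^{-5/2}$ and $\Delta q^2\ge4$. On $\{q\le q_1\}$, the metric $\hat g_\eps$ differs from $g_{TN}$ by $O(q_1+\eps^{1/4})$. If $q_1$ and $\eps$ are small, both inequalities hold for $\hat g_\eps$ with half the constants. Then
\[
b=8C_1\eps^{3/4}q^{-1/2}+\tfrac12C_0(q_1^2-q^2)
\]
satisfies $-\Delta b\ge C_0+C_1\eps^{3/4}q^{-5/2}$. Decreasing $q_1$ and $\eps$, we also have $0\le b\le\frac12$.

Let $w$ be the maximum of $|W^+|$ on $\{q\le q_1\}$. The function $|W^+|-wb$ is subharmonic. On $\{q=q_1\}$, the metric converges locally to $g_0$. Hence $w\le\frac1{10}+o(1)+\frac w2$, which proves \eqref{Wplus}. In particular, $|W^+|$ is bounded on the whole manifold, independently of $\eps$.

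\medskip
{\bf Step 5.} \emph{Stability.} Suppose $(L+\tau)h=0$ and $|h|\le C\rho^s$. As before, $\tr h=0$. Regard $h$ as an anti-self-dual 2-form with values in $\Lambda^+$. On $\Lambda^-\otimes\Lambda^+$ we have $\mathring R=1+W^-+W^+$, each Weyl operator acting on its own factor. The curvature of the bundle $\Lambda^+$ is self-dual, because the metric is Einstein. So the coupled Hodge Laplacian is $D^*D-2W^--4$, and
\[
L=(dd^*+d^*d)+2(1-W^+).
\]
For compactly supported $\chi$, it follows that
\begin{equation}\label{chiral}
\int2|d^*(\chi h)|^2+(2-2|W^+|+\tau)\chi^2|h|^2\le\int|d\chi|^2|h|^2 .
\end{equation}
The integral of $|h|^2$ over a ball grows at most linearly with the radius. Thus the right side tends to zero for suitable $\chi\to1$. By Step 4, $h=0$ if $\tau$ exceeds a constant independent of $\eps$.

Suppose then that there are nonzero solutions $h_\eps$, with $\eps\to0$ and $\tau_\eps\to\tau$. Use \eqref{chiral} with $\chi$ supported in $\{q<q_1\}$ and equal to 1 on $\{q\le q_1/2\}$. By \eqref{Wplus}, $h_\eps$ cannot vanish on $\{q\ge q_1/2\}$. Normalize it so that the supremum of $\rho^{-s}|h_\eps|$ on this set is 1. Then
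\begin{equation}\label{L2}
\eps^{-1}\int_{q\le q_1/2}|h_\eps|^2+|d^*h_\eps|^2\le C .
\end{equation}

Choose points in $\{q\ge q_1/2\}$ where $\rho^{-s}|h_\eps|\ge\frac12$. If they leave every compact subset of $Y$, we obtain a nonzero solution on a flat black hole or on the upper half-space. This is impossible.

Otherwise, unwrap the circle locally and use \eqref{L2} with elliptic estimates. A subsequence converges to a nonzero circle-invariant solution $h$ on $(Y\setminus\{o\})\times S^1$. Both $h$ and $d^*h$ are in $L^2$ near $\{o\}\times S^1$. This circle has codimension 3, so it can be cut off by functions whose gradients tend to zero in $L^2$. Hence $d^*h\in L^2$ as a distribution across the circle. On anti-self-dual forms $d^*$ has injective symbol, so $h\in H^1_{loc}$. The same cutoffs now show that $(L+\tau)h=0$ across the circle. This contradicts the stability of $g_0$, and completes the proof of Proposition \ref{blocks}. \qed

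\section{Plumbings and Renormalized Volumes.}

Take finitely many pieces, with the metrics of Proposition \ref{blocks}. Pair up their legs by linear identifications of the tori, to obtain a closed 3-manifold $M$. A \emph{state} is a choice of one block for each piece, such that paired legs have the same slope. Gluing the blocks of a state along their faces gives a 4-manifold with boundary $M$.

\begin{lemma}\label{states}
The manifolds of all states are simultaneously Einstein.
\end{lemma}

\begin{proof}
Cut each leg at a distance tending to infinity. Join paired legs by necks \eqref{neck} whose lengths tend to infinity, using any fixed paths between the flat metrics. This gives a sequence of metrics on $M$ which does not depend on the state.

Given a state, fill each neck with the common slope of its two legs, and patch it to the blocks. The result is a uniform sequence. Its limits are the blocks, flat black holes and the upper half-space. Now apply Proposition \ref{pert} to each of the finitely many states.
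\end{proof}

Let $S$ be an embedded 2-sphere of self-intersection $0$ or $\pm1$. \emph{Surgery} on $S$ replaces a tubular neighborhood by $S^1\times B^3$ or by $B^4$, respectively. The result does not depend on the gluing map, since all diffeomorphisms of the boundaries of these manifolds extend \cite{Ce,LP}.

\begin{proposition}\label{plumb}
Let $\A_1,\dots,\A_k$ be finite families of embedded 2-spheres of self-intersection $0$ or $\pm1$ in an oriented 4-manifold. Suppose the spheres in each family are disjoint, the whole collection has only transverse double points, and each sphere contains at least two double points. Let $N_\A$ be a regular neighborhood of the union, and let $N_j$ be obtained from $N_\A$ by surgery on $\A_j$. Then $N_1,\dots,N_k$ are simultaneously Einstein.
\end{proposition}

\begin{proof}
The plumbing $N_\A$ is the union of a ball $D^2\times D^2$ about each double point and a disc bundle over each punctured sphere. Accordingly, $\partial N_\A$ contains a piece $M_{e,d}$ for each sphere $S$, where $e=|S\cdot S|$ and $d$ is the number of double points on $S$. Call its fiber $f_S$.

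At a double point of $S$ and $S'$, the two pieces are joined by a region $T^2\times[0,1]$. There $f_S,f_{S'}$ form a basis of homology. The meridian of the leg of $S$ is $f_{S'}$, and the meridian of the leg of $S'$ is $f_S$. We regard this region as a further piece $M_{1,2}$, with $\mu_1=f_S$ on the side of $S$ and $\mu_2=f_{S'}$ on the side of $S'$.

Define the $j$-th state as follows.
\begin{itemize}
\item Use (T) for the spheres in $\A_j$, and (B) for all other spheres.
\item At a double point of two spheres outside $\A_j$, use (T). Its slopes $f_S$ and $f_{S'}$ match the adjacent blocks (B).
\item At a double point of $S\in\A_j$ and $S'\notin\A_j$, use the product block with slope $f_{S'}$. This matches (T) on the side of $S$ and (B) on the side of $S'$.
\end{itemize}
There are no other double points, since the spheres of $\A_j$ are disjoint.

To identify the manifold of this state, add an external collar to it and to $N_\A$. The collar and the blocks (B) are common to both. At a double point of two spheres outside $\A_j$, both manifolds have a 4-ball. For $S\in\A_j$, the disc bundle over the punctured sphere and the adjacent balls form a tubular neighborhood of $S$. In the state, this neighborhood is replaced by the block (T) with a product attached to each face. That union is again $S^1\times B^3$ or $B^4$. So the manifold of the state is $N_j$, relative to the boundary. The result follows from Lemma \ref{states}.
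\end{proof}

Next we adjust the renormalized volumes, without changing the manifolds.

\begin{proposition}\label{vol}
Let $\bar X_1,\dots,\bar X_k$ be connected, oriented and simultaneously Einstein, and let $v_j\in\R$. Then they carry strictly stable AH Einstein metrics $g_j$ with a common conformal infinity, such that $\V(g_j)-v_j$ is independent of $j$. All nearby conformal classes also have strictly stable fillings on every $X_j$.
\end{proposition}

\begin{proof}
Let $\mu_1,\mu_2$ be a basis of $H_1(T^2)$. Form the chain of pieces
\[
M_{0,1},\quad M_{1,2},\quad M_{1,2},\quad M_{0,1}.
\]
The first has meridian $\mu_1$, and the last has meridian $\mu_2$. Each middle piece has meridian $\mu_1$ on the left and $\mu_2$ on the right. Use (T) for the two outer pieces. For the middle pieces, use either (P$_1$), (T) or (T), (P$_2$). These two states have slopes $\mu_1$ and $\mu_2$ on the central neck. Each is a 4-ball with products attached to its faces, and so is diffeomorphic to $B^4$.

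Give the central neck length $\ell$, and let its path $G_\xi(u)$ depend smoothly on $\xi\in[-1,1]$. Give all other necks and legs length $\sqrt\ell$. For the flat black hole, $\int|W|^2$ is a positive constant times the area of the base surface. By the conformal rescaling in \S2, the integral per unit length of a neck with constant metric $G$ and slope $\mu$ is $c_0\operatorname{area}(G)/|\mu|_G^3$, where $c_0>0$. Put
\[
I_a(\xi)=c_0\int_0^1\frac{\operatorname{area}(G_\xi(u))}{|\mu_a|^3_{G_\xi(u)}}\,du\quad(a=1,2),\qquad J=I_2-I_1 .
\]
Choose the paths so that $J(-1)<0<J(1)$. For this, let $G_{-1}$ stay for most of the interval at a metric in which $\mu_1$ is shorter than $\mu_2$, and let $G_1$ do the opposite.

Take $k$ copies of this chain, with parameters $\xi=(\xi_1,\dots,\xi_k)\in[-1,1]^k$. Join the first piece of each copy to $M$ by a 1-handle as in \S3, cutting at $v=\sqrt\ell$. The argument of Step 1 there applies equally to blocks. The resulting boundary metric is independent of $j$. For the manifold $X_j$, use slope $\mu_2$ on the central neck of the $j$-th copy, and slope $\mu_1$ in the other copies. We have taken boundary connected sums with balls, so by \cite{Ce} the manifolds are unchanged relative to their common boundary.

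For $\ell\to\infty$ and any sequence of parameters, the patched metrics satisfy the hypotheses of Proposition \ref{pert}. So for large $\ell$ and all $\xi$, Remark \ref{smooth} gives strictly stable AH Einstein metrics $g_j(\xi)$ with a common conformal infinity. They depend continuously on $\xi$, being fixed points of uniform contractions.

We have $W=O(\rho^{s'})$ uniformly, and $s'>\frac32$. Hence $\int|W|^2$ is continuous in $\xi$, and the regions outside the central necks contribute $O(\sqrt\ell)$ to it. On the central necks, the metrics converge locally to flat black holes. Uniformly in $\xi$, therefore,
\[
\int_{X_j}|W|^2=\ell\big(I(\xi)+J(\xi_j)+o(1)\big),\qquad I(\xi)=\sum_iI_1(\xi_i).
\]
Anderson's Gauss--Bonnet formula \cite{A2} states that
\[
\V(g)=\frac{4\pi^2}3\chi(X)-\frac16\int_X|W|^2,
\]
where $\chi(X)$ is the Euler characteristic. Consequently
\[
-\frac6\ell\big(\V(g_j(\xi))-v_j\big)-I(\xi)=J(\xi_j)+o(1).
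\]
For large $\ell$, the $j$-th of these functions is negative on the face $\xi_j=-1$ and positive on the face $\xi_j=1$. By the Poincar\'e--Miranda theorem, all $k$ functions vanish at some $\xi$. There $\V(g_j)-v_j$ is independent of $j$.

For the last statement, let $\gamma_i$ be any sequence converging smoothly to the common boundary metric $\gamma$. Apply Proposition \ref{pert} and Remark \ref{smooth} to $g_j+\chi(\rho)\rho^{-2}(\gamma_i-\gamma)$, where $\chi$ is a cutoff on the collar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $k\ge2$, by repeating a manifold. Make each $Z_j$ simply connected by surgery on finitely many disjoint circles. Then add copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$, at least one of each, until all the intersection forms are isomorphic.

By Wall's theorem \cite{Wa}, closed simply connected 4-manifolds with isomorphic forms become diffeomorphic after adding enough copies of $S^2\times S^2$. When the form is odd, adding $S^2\times S^2$ is the same as adding $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ \cite[\S5.2]{GS}. We thus obtain one manifold $Z$ and, for each $j$, a nonempty family $\A_j$ of disjoint spheres in $Z$ on which surgery gives $Z_j$. The family consists of the belt spheres of the circle surgeries and the projective lines in the added summands.

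Put the families in general position. Push a finger from each sphere through a sphere of another family, along an arc missing the remaining spheres. This changes each family by an isotopy, and every sphere now contains at least two double points. By Proposition \ref{plumb}, the manifolds $N_j$ are simultaneously Einstein.

The exterior $\Omega=Z\setminus\operatorname{int}N_\A$ is connected, and $Z_j=N_j\cup\Omega$ for every $j$. Choose a handle decomposition of $\Omega$ relative to $\partial N_\A$, ordered by index, with a single 4-handle. The union of the 3-handles and the 4-handle is a copy of $H_N$, for some $N$. So $Z_j\setminus\operatorname{int}H_N$ is obtained from $N_j$ by attaching handles of index at most 2, and these handles are the same for all $j$. The theorem follows from Propositions \ref{handle} and \ref{vol}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cork}]
Let $Z$ be $B^4$ with 0-framed 2-handles attached along $A\cup B$. Move $A$ by a generic isotopy into a ball disjoint from $B$, allowing it to cross $B$. We may assume that every component takes part in at least two crossings. Trace this motion in a collar of $\partial B^4$, and cap off the resulting unlink by standard discs, each with one minimum of the radius.

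With the cores of the 2-handles, these discs form two families of spheres of self-intersection zero, as in Proposition \ref{plumb}. The discs of each family form a standard system for the corresponding unlink. So the two surgeries on $Z$ give $X_A$ and $X_B$.

Build the exterior $\Omega$ of the spheres inward from $\partial Z$. The 2-handles with their cores removed contribute only a collar. In $B^4$, use the level sets of the radius, as in \cite[\S6.2]{GS}. Passing a double point adds a 2-handle, passing a minimum adds a 3-handle, and the center adds a 4-handle. Turned over, this builds $\Omega$ from $\partial N_\A$ by handles of index at most 2. Now apply Propositions \ref{plumb}, \ref{handle} and \ref{vol}.
\end{proof}

\begin{remark}
The class $[\gamma]$ and the integer $N$ in Theorem \ref{main} are produced by the construction, and depend on the list of manifolds. The theorem does not decide whether a conformal class given in advance has a filling. The handlebody $H_N$ is removed only because Proposition \ref{handle} does not cover handles of index 3.
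\end{remark}

\end{document}
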